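# The generalized Oort conjecture and the classification of Oort groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Obus's generalization of the Oort conjecture: for groups with cyclic Sylow $p$-subgroup, the KGB obstruction is the only obstruction to the local lifting problem. We also prove that the dihedral group of order $2p^n$ is a local Oort group for every prime $p$, including $p=2$. This completes the classification of local and global Oort groups. In all these cases the versal deformation ring is a flat complete intersection over the Witt vectors. Finally, we solve Saïdi's refined lifting problem for towers of cyclic $p$-extensions. The proofs do not use the Oort conjecture, and they give a short new proof of it.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $W=W(k)$. A *local action* of a finite group $G$ is an injective homomorphism $G\to\operatorname{Aut}_k k[[z]]$. It *lifts* if it is the reduction of an action on $\mathcal O[[z]]$ for some discrete valuation ring $\mathcal O\supseteq W$ finite over $W$.

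A group with a local action is *cyclic-by-$p$*: it has a normal Sylow $p$-subgroup with cyclic quotient. Such a group is a *local Oort group* if all its local actions lift. A finite group is an *Oort group* if all its faithful actions on smooth projective connected $k$-curves lift to characteristic zero. We write $D_N$ for the dihedral group of order $2N$.

### Previous results

* Cyclic groups are local Oort groups. This is the Oort conjecture, proved by Obus–Wewers [OW] and Pop [Po] after work of Sekiguchi–Oort–Suwa [SOS] and Green–Matignon [GM].
* A local Oort group must be cyclic, or $D_{p^n}$, or $A_4$ with $p=2$. This is due to Chinburg–Guralnick–Harbater [CGH2] and Brewis–Wewers [BrW].
* The non-cyclic groups known to be local Oort were $A_4$ (Bouw, Obus [O2]), $D_2$ (Pagot [Pa]), $D_4$ (Weaver [We]), $D_p$ for odd $p$ (Bouw–Wewers [BW]), $D_9$ (Obus [O1]), $D_{25}$ and $D_{27}$ (Dang–Das–Karagiannis–Obus–Thatte [DDKOT]), and most recently $D_{p^2}$ for all odd $p$ (Kalita–Ray [KR]).
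* Obus conjectured that for $G=\mathbb Z/p^n\rtimes\mathbb Z/m$ the KGB obstruction of [CGH2] is the only obstruction to lifting [O1, Conjecture 1.9]. Beyond the groups above, this was known for $n=1$ [BW, BWZ] and for special sequences of ramification jumps [O1, KR]. A counterexample for $D_{125}$ was claimed in [KT], but Dang–Vasiu [DV] showed that the argument is incorrect.
* Saïdi [Sa] conjectured that every lift of a subcover of a cyclic cover extends to a lift of the whole cover. Dang proved this for $\mathbb Z/4$ [D1], proved the equal-characteristic analogue [D2], and showed that the Hurwitz tree obstruction to it vanishes [D3].

### New results

**Theorem A (Obus's conjecture).** *Let $G=\mathbb Z/p^n\rtimes\mathbb Z/m$ with $p\nmid m$. A local $G$-action lifts if and only if its KGB obstruction vanishes. Explicitly, it lifts if and only if $G$ is cyclic or the first ramification jump of $\mathbb Z/p^n$ is congruent to $-1$ modulo $m$.*

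**Theorem B (classification).** *The local Oort groups for $k$ are exactly the cyclic groups, the groups $D_{p^n}$, and, if $p=2$, the group $A_4$. A finite group is an Oort group for $k$ if and only if each of its cyclic-by-$p$ subgroups is on this list.*

Both theorems follow from a structural result.

**Theorem C.** *Consider a local action of a group listed in the first sentence of Theorem B, or a local action as in Theorem A with vanishing KGB obstruction. Its versal deformation ring is a complete intersection and is flat over $W$.*

A relative version of the argument treats towers.

**Theorem D (lifting in towers).** *Let a cyclic $p$-group $G$ act faithfully on $k[[z]]$. Let $H\subseteq G$ be a subgroup and write $k[[z]]^H=k[[w]]$. Suppose given a lift of the $G/H$-action to $\mathcal O[[w]]$. Then, for some finite extension $\mathcal O'$ of $\mathcal O$, the $G$-action has a lift to $\mathcal O'[[z]]$ with a $G/H$-equivariant isomorphism $\mathcal O'[[z]]^H\cong\mathcal O'[[w]]$ reducing to the identity.*

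This is the local statement to which Saïdi's conjecture reduces; see the introductions of [D1, D3]. Our method gives no bound on the rings over which the lifts are defined.

### Method

We do not construct lifts. Write the versal deformation ring as $R=W[[x_1,\dots,x_h]]/I$. We show that $I$ needs at most $o$ generators, for an explicit number $o$, and separately that $\dim R/pR\le h-o$. Then $p$ is a nonzerodivisor in $R$. This strategy is familiar from the deformation theory of Galois representations [dJ, BIP].

The usual obstruction space $H^2(G,\Theta)$, where $\Theta$ is the module of vector fields, is too large for this purpose. Cornelissen and Kato noticed in examples that obstructions fill only part of it [CK, Remark 4.5.2]. We cut it down to the right size using the fact that $\tau(z)-z$ divides $\tau^j(z)-z$ for every automorphism $\tau$ of a disc. This divisibility is classical in dynamics; compare [Lu].

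For dihedral $2$-groups and $A_4$ we combine it with their presentations as spherical triangle groups. Indeed, the local Oort groups turn out to be exactly the cyclic-by-$p$ subgroups of $\mathrm{SO}(3)$. The bound on $\dim R/pR$ comes from counting covers over finite fields by class field theory.

## 2. Preliminaries

### 2.1 Notation

Fix a local action of $G\ne1$. Put $L=k((z))$ and $F=L^G=k((t))$. Let $d$ be the different exponent of $L/F$, and put
$$e=\lceil d/|G|\rceil .$$
Let $\Theta=k[[z]]\partial_z$, with $G$ acting by conjugation. The derivation $\partial_t$ is $G$-invariant, and we use it to identify the $G$-module $L\partial_z=L\partial_t$ with $L$. Then
$$\Theta=z^dk[[z]],\qquad \Theta^G=t^ek[[t]].$$
For a subgroup $\Gamma$, put $\operatorname{Tr}_\Gamma=\sum_{g\in\Gamma}g$.

We write $a(\cdot)$ for the Artin conductor and use standard ramification theory [Se, Chapters III–VI]. In particular, let $E=L^\Gamma$ have maximal ideal $\mathfrak p_E$ and different exponent $d_E$ over $F$. For a one-dimensional character $\chi$ of $\Gamma$ and an integer $i$,
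$$a(\operatorname{Ind}_\Gamma^G\chi)=d_E+a(\chi),\qquad \operatorname{Tr}_{E/F}(\mathfrak p_E^i)=t^{\lfloor (i+d_E)/[E:F]\rfloor}k[[t]].\tag{2.1}$$

### 2.2 The four types

We consider actions of four types. In each, $P$ is an abelian normal subgroup with cyclic quotient, and $m=[G:P]$.

* **(C)** $G=P$ is cyclic.
* **(M)** $G=P\rtimes C$, with $P$ cyclic of order $p^n>1$ and $C$ cyclic of order $m>1$ prime to $p$. The first ramification jump of $P$ is $\equiv-1\pmod m$.
* **(D)** $p=2$, $G=D_{2^n}$ with $n\geq1$, and $P$ is cyclic of index $2$.
* **(A)** $p=2$, $G=A_4$, and $P=(\mathbb Z/2)^2$.

For a local action of $P\rtimes C$ with $P$ a nontrivial cyclic $p$-group, let $\theta\colon C\to k^\times$ be the faithful character on $(z)/(z^2)$. Let $\psi\colon C\to\mathbb F_p^\times$ give the conjugation action on $P/P^p$. Then $\psi=\theta^l$ for every lower jump $l$ of $P$ [Se, IV, Proposition 9].

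The jump condition in (M) is therefore equivalent to $\psi=\theta^{-1}$. It implies that $m\mid p-1$ and that all lower jumps of $P$ are $\equiv-1\pmod m$. It holds for every local action of $D_{p^n}$ with $p$ odd. For non-cyclic $P\rtimes C$, it is equivalent to the vanishing of the KGB obstruction [O1, Proposition 1.6]. So the four types cover all nontrivial actions in Theorem C.

Choose a one-dimensional complex character $\xi$ of $P$, faithful in types (C), (M), (D) and nontrivial in type (A). Let $\eta$ be a one-dimensional character of $G$ with kernel $P$. Put
$$\beta=\begin{cases}\xi&\text{in type (C)},\\ (\operatorname{Ind}_P^G\xi+\eta)/m&\text{in types (M), (D)},\\ (\operatorname{Ind}_P^G\xi)/2&\text{in type (A)},\end{cases}\qquad\qquad b=a(\beta).$$
In each case $\beta$ is a positive rational multiple of the character of a faithful representation. The number $b$ plays the role of the number of branch points of a lift.

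### 2.3 Deformation theory

Test rings $A$ are Artinian local $W$-algebras with residue field $k$. Let $\operatorname{Def}(A)$ be the set of lifts $G\to\operatorname{Aut}_AA[[z]]$ of the given action, modulo conjugation by automorphisms that reduce to the identity. We use two results of Bertin and Mézard [BM, §2, Théorème 3.3.4 and Corollaire 3.3.5].

**(BM1)** The functor $\operatorname{Def}$ has a hull $R$, and its tangent space is $H^1(G,\Theta)$. We put $h=\dim_kH^1(G,\Theta)$.

**(BM2)** Let $\pi\colon Y\to X$ be a $G$-Galois cover of smooth projective connected $k$-curves, with $Y$ of genus at least $2$. The equivariant deformation functor of $Y$ is pro-represented by a ring $R_Y$. It maps smoothly to the product of the local deformation functors, one for each branch point. If these have hulls $R_1,\dots,R_\ell$, then $R_Y$ is a power series ring over $R_1\widehat\otimes_W\cdots\widehat\otimes_WR_\ell$ in $\dim H^1(X,(\pi_*T_Y)^G)$ variables.

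A *small extension* is a surjection $A'\to A$ whose kernel $J$ is killed by $\mathfrak m_{A'}$. The map $\operatorname{Aut}A'[[z]]\to\operatorname{Aut}A[[z]]$ is then surjective, with kernel $\{1+v:v\in\Theta\otimes_kJ\}$.

An *obstruction theory* with values in a $k$-vector space $\mathrm{Ob}$ assigns an element of $\mathrm{Ob}\otimes_k J$ to each small extension and each deformation over $A$. This element must be functorial, and must vanish exactly when the deformation lifts to $A'$. The next two lemmas are standard.

**Lemma 2.1.** *Write a hull as $S/I$, where $S$ is a power series ring over $W$ with maximal ideal $\mathfrak m$ and $I\subseteq\mathfrak m^2+pS$. An obstruction theory gives an injective linear map $\omega\colon(I/\mathfrak mI)^*\to\mathrm{Ob}$.*

*Proof.* By Artin–Rees, choose $N$ with $I\cap\mathfrak m^N\subseteq\mathfrak mI$. Then
$$A'=S/(\mathfrak mI+\mathfrak m^N)\longrightarrow A=S/(I+\mathfrak m^N)$$
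is a small extension with kernel $I/\mathfrak mI$. The obstruction of the versal deformation defines $\omega$.

Suppose $\omega(\lambda)=0$. The versal deformation then lifts to $A''=A'/\ker\lambda$, so $S/I\to A$ lifts to $S/I\to A''$. The resulting map $S\to A''$ differs from the natural one by a $W$-derivation with values in $\ker(A''\to A)$. Such a derivation kills $\mathfrak m^2+pS$. Hence the natural map $S\to A''$ kills $I$, so $\lambda=0$. ∎

**Lemma 2.2.** *Let $B$ be a complete Noetherian local $\mathcal O$-algebra with residue field $k$, flat over $\mathcal O$. Then there is a local $\mathcal O$-algebra map from $B$ to a finite extension $\mathcal O'$ of $\mathcal O$.*

*Proof.* Extend a uniformizer $\varpi$ of $\mathcal O$ to a system of parameters $\varpi,y_1,\dots,y_r$ of $B$. Then $B/(y_1,\dots,y_r)$ is one-dimensional and finite over $\mathcal O$. Take the normalization of a one-dimensional integral quotient. ∎

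## 3. The key lemma

Let $\Gamma\subseteq G$ be a nontrivial cyclic subgroup. Write $k[[z]]^\Gamma=k[[w]]$, and let $f$ be the Artin conductor of a faithful one-dimensional character of $\Gamma$. Define
$$\Lambda_\Gamma=w^fk[[w]]\,\partial_w .$$

**Lemma 3.1.** *Let $\sigma$ generate $\Gamma$, and put $N=|\Gamma|$. Let $A'\to A$ be a small extension with kernel $J$. Suppose that $\tilde\sigma\in\operatorname{Aut}A'[[z]]$ lifts $\sigma$ and that $\tilde\sigma^N=1+\delta$ with $\delta\in\Theta\otimes J$. Then $\delta\in\Lambda_\Gamma\otimes J$.*

*Proof.* Let $l\ge0$ be the largest integer for which the ramification group $\Gamma_l$ is nontrivial. Let $d_\Gamma=\operatorname{ord}_z(dw/dz)$. Then
$$Nf=\sum_{i=0}^l|\Gamma_i|=d_\Gamma+l+1.$$
The coefficient of $\partial_z$ in $w^i\partial_w$ has order $Ni-d_\Gamma$. Therefore
$$\Lambda_\Gamma=(z^{l+1}\Theta)^\Gamma.\tag{3.1}$$
Since $\tilde\sigma^N$ commutes with $\tilde\sigma$, the element $\delta$ is $\Gamma$-invariant. It remains to show that $z^{l+1}$ divides $\delta(z)$.

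Put $j=|\Gamma_l|$, $\tilde\tau=\tilde\sigma^{N/j}$ and $\varphi=\tilde\tau(z)-z$. The reduction $\bar\varphi\in k[[z]]$ has order $l+1$. For every $y\in A'[[z]]$, the series $\tilde\tau(y)-y=y(z+\varphi)-y(z)$ is divisible by $\varphi$. Hence
$$\delta(z)=\tilde\tau^j(z)-z=\sum_{i=0}^{j-1}(\tilde\tau-1)(\tilde\tau^iz)=\varphi\Psi$$
for some $\Psi\in A'[[z]]$.

Since $\bar\varphi\neq0$, the image of $\varphi$ in $A[[z]]$ is a nonzerodivisor. The image of $\varphi\Psi$ is zero, so $\Psi$ has coefficients in $J$. Thus $\delta(z)=\bar\varphi\Psi\in z^{l+1}k[[z]]\otimes J$. ∎

Replacing $\tilde\sigma$ by $(1+v)\tilde\sigma$ replaces $\delta$ by $\delta+\operatorname{Tr}_\Gamma v$. Applying the lemma to $k[\varepsilon]\to k$ gives
$$\operatorname{Tr}_\Gamma\Theta\subseteq\Lambda_\Gamma.\tag{3.2}$$

## 4. The number of equations

**Proposition 4.1.** *For an action of any of the four types, $\operatorname{Def}$ has an obstruction theory with values in a space of finite dimension $o$, where $h-o\ge b-e$.*

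### 4.1 Complexes

For a $k[G]$-module $V$ we define a complex $K(V)$. It begins in degree $-1$ with the inclusion of $V^G$.

**Type (C).** With $G=\langle\sigma\rangle$, take
$$V^G\to V\xrightarrow{\sigma-1}V\xrightarrow{\operatorname{Tr}_G}V^G .$$

**Type (M).** Let $P=\langle\sigma\rangle$, and let a superscript $\psi$ denote the $\psi$-eigenspace for $C$. Project $\sigma-1$ to the $\psi$-eigenspace of $k[P]$ under conjugation. This gives a generator $y$ of the augmentation ideal with $cyc^{-1}=\psi(c)y$ for $c\in C$. Take
$$V^G\to V^C\xrightarrow{\ y\ }V^\psi\xrightarrow{\operatorname{Tr}_P}(V^P)^\psi .$$

**Types (D) and (A).** Use the presentation
$$G=\langle g_1,g_2\mid g_1^{n_1}=g_2^{n_2}=g_3^{n_3}=1\rangle,\qquad g_3=g_1g_2,$$
where $(n_1,n_2,n_3)$ is $(2,2,2^n)$ or $(2,3,3)$. Put $\Gamma_j=\langle g_j\rangle$. In type (D) we arrange that $\Gamma_3=P$. Take
$$V^G\to V\to V\oplus V\xrightarrow{\ \partial\ }\bigoplus_{j=1}^3V^{\Gamma_j}\xrightarrow{\ T\ }V^G.$$
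The second map is $v\mapsto((g_1-1)v,(g_2-1)v)$, and
$$\partial(v_1,v_2)=\big(\operatorname{Tr}_{\Gamma_1}v_1,\ \operatorname{Tr}_{\Gamma_2}v_2,\ \operatorname{Tr}_{\Gamma_3}(v_1+g_1v_2)\big),$$
$$T(x_1,x_2,x_3)=T_1x_1+T_2x_2-T_3x_3,\qquad T_j=\sum_{g\in G/\Gamma_j}g .$$

**Lemma 4.2.** *In all types, $K(V)$ is exact in degrees $-1$ and $0$, and $H^1(K(V))=H^1(G,V)$. If $V$ is free, then $K(V)$ is exact in every degree.*

*Proof.* Type (C) is the usual periodic resolution.

In type (M), let $\epsilon_1,\epsilon_\psi\in k[C]$ be the idempotents of the characters $1$ and $\psi$. Right multiplication by $\operatorname{Tr}_P$ and by $y$ gives a sequence
$$k[G]\epsilon_\psi\to k[G]\epsilon_\psi\to k[G]\epsilon_1\to k\to0.$$
Its first three terms are projective over $k[G]$ and free of rank one over $k[P]=k[y]/(y^{p^n})$. So it is exact and begins a projective resolution of $k$, which proves the first assertion. For free $V$, take eigenspaces in the exact sequence $0\to V^P\to V\xrightarrow{y}V\to V^P\to0$.

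In types (D) and (A), the presentation identifies $\ker\partial$ with the space of crossed homomorphisms $G\to V$. This proves the first assertion. For $V=k[G]$ we have $H^1(G,V)=0$, and $T$ is surjective. Exactness in degree $2$ then follows by counting dimensions, because $\sum_j|G|/n_j=|G|+2$. ∎

The $k[G]$-module $L$ is free, by the normal basis theorem. Define a subcomplex $M\subseteq K(L)$ as follows. Put $M^i=K^i(\Theta)$ for $i\le1$, and
$$M^2=\Lambda_G\ \text{ in type (C)},\qquad M^2=\Lambda_P^\psi\ \text{ in type (M)},\qquad M^2=\bigoplus_j\Lambda_{\Gamma_j}\ \text{ in types (D), (A)}.$$
Let $M^3$ be the image of $M^2$. It is zero in types (C) and (M).

By (3.2), $M$ is a subcomplex. Each $M^i$ is a $k[[t]]$-lattice in the $F$-vector space $K^i(L)$. So $M$ has finite-dimensional cohomology, concentrated in degrees $1$ and $2$. We have $\dim H^1(M)=h$. Put
$$\mathrm{Ob}=H^2(M),\qquad o=\dim_k\mathrm{Ob}.$$

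### 4.2 The obstruction theory

Take a deformation over $A$ and a small extension $A'\to A$ with kernel $J$. The preimage $\mathcal E$ of $G$ in $\operatorname{Aut}A'[[z]]$ is an extension of $G$ by $\Theta\otimes J$. The deformation lifts if and only if $\mathcal E$ splits.

**Type (C).** Lift $\sigma$ to $\tilde\sigma\in\mathcal E$ and write $\tilde\sigma^{|G|}=1+\delta$. By Lemma 3.1, $\delta$ has a class in $(\Lambda_G/\operatorname{Tr}_G\Theta)\otimes J=\mathrm{Ob}\otimes J$. The class is independent of $\tilde\sigma$, and it vanishes exactly when $\mathcal E$ splits.

**Type (M).** Since $p\nmid[G:P]$, the extension splits if and only if it splits over $P$. So we use the obstruction $[\delta]\in(\Lambda_P/\operatorname{Tr}_P\Theta)\otimes J$ of the $P$-action.

Let $\tilde c\in\mathcal E$ lift $c\in C$, and write $c\sigma c^{-1}=\sigma^i$. Both $\tilde c\tilde\sigma\tilde c^{-1}$ and $\tilde\sigma^i$ lift the generator $\sigma^i$ of $P$. Comparing their $p^n$-th powers gives $c[\delta]=i[\delta]=\psi(c)[\delta]$. Hence $[\delta]$ lies in
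$$(\Lambda_P/\operatorname{Tr}_P\Theta)^\psi\otimes J=\mathrm{Ob}\otimes J.$$

**Types (D) and (A).** Choose lifts $\tilde g_1,\tilde g_2\in\mathcal E$, put $\tilde g_3=\tilde g_1\tilde g_2$, and write $\tilde g_j^{n_j}=1+\delta_j$. By Lemma 3.1, $\delta=(\delta_1,\delta_2,\delta_3)$ lies in $M^2\otimes J$. Replacing $\tilde g_i$ by $(1+v_i)\tilde g_i$ for $i=1,2$ adds $\partial(v_1,v_2)$ to $\delta$.

Since $H^2(G,L)=0$, the pushout of $\mathcal E$ along $\Theta\subseteq L$ splits. Thus $\delta\in\partial(L\oplus L)\otimes J$, and so $T\delta=0$. The class of $\delta$ in $\mathrm{Ob}\otimes J$ vanishes exactly when the lifts can be chosen to satisfy the three relations, that is, when $\mathcal E$ splits.

In all types the class is functorial. It is unchanged under conjugation by an automorphism reducing to the identity. So we have an obstruction theory.

### 4.3 The Euler characteristic

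Normalize the valuation $v$ of $L$ by $v(t)=1$. There is an isomorphism
$$L\otimes_FL\xrightarrow{\sim} L\otimes_kk[G],\qquad x'\otimes x\mapsto\sum_{g\in G}x'\,g^{-1}(x)\otimes g .$$
It is $L$-linear in the first factors and $G$-equivariant in the second. It therefore identifies the complexes $L\otimes_FK(L)$ and $L\otimes_kK(k[G])$.

For a $k[[t]]$-lattice $N\subseteq K^i(L)$, express a basis of $N$ in terms of a $k$-basis of $K^i(k[G])$. Let $\nu(N)\in\mathbb Q$ be the valuation of the determinant. It does not depend on either basis, and $\nu(N')-\nu(N)=\dim_kN/N'$ for $N'\subseteq N$.

For the valuation ring of $E=L^\Gamma$, the square of this determinant is the discriminant of $E/F$. Hence
$$\nu(\mathfrak p_E^i)=i+d_E/2.\tag{4.1}$$

Let $Z^i$ and $B^i$ be the cycles and boundaries of $M$. Define $\nu(Z^i)$ and $\nu(B^i)$ in the same way, using a $k$-basis of the cycles in $K^i(k[G])$. Since $K(k[G])$ is exact, choosing adapted bases gives
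$$\nu(M^i)=\nu(Z^i)+\nu(B^{i+1}),\qquad \dim H^i(M)=\nu(B^i)-\nu(Z^i).$$
Take alternating sums and use $\nu(M^{-1})=e$. With $\nu(0)=0$, we obtain
$$h-o+e=\nu(M^0)-\nu(M^1)+\nu(M^2)-\nu(M^3).\tag{4.2}$$
It remains to show that the right side is at least $b$.

**Type (C).** Here $M^0=M^1$ and $M^2=t^bk[[t]]$. The right side equals $b$.

**Type (M).** Choose $z$ with $c(z)=\theta(c)z$ for $c\in C$. Put $w=\prod_{g\in P}g(z)$. Since $p^n\equiv1\pmod m$, we have $c(w)=\theta(c)w$, and we may take $t=w^m$.

Let $f=a(\xi)$, and let $l$ be the last lower jump of $P$. Then
$$p^nf=(l+1)+\sum_{1\ne g\in P}\operatorname{ord}_z(gz-z).$$
Every term on the right is divisible by $m$, so $m\mid f$. By (2.1),
$$b=\frac{(m-1+f)+1}{m}=1+\frac fm.$$

Transitivity of the different in $L/L^C/F$ gives $d\equiv-1\pmod m$. Since $\psi=\theta^{-1}$, it follows that
$$M^0=z^{d+1}k[[z^m]],\qquad M^1=z^dk[[z^m]],\qquad M^2=w^{f+m-1}k[[t]].$$
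For both $M^0$ and $M^1$, the matrix defining $\nu$ is $(g^{-1}x_i)$, where $(x_i)$ is a basis and $g$ runs through $P$. As $M^0=zM^1$, we get $\nu(M^0)-\nu(M^1)=p^nv(z)=1/m$. Also $\nu(M^2)=(f+m-1)/m$. The right side of (4.2) is $1+f/m=b$.

**Types (D) and (A).** The character $2\beta$ is that of an embedding $G\subset\mathrm{SO}(3)$. The points of the sphere with nontrivial stabilizer form the $G$-set $\coprod_jG/\Gamma_j$. Let $\chi_j$ be the faithful character by which $\Gamma_j$ rotates the oriented tangent plane at the corresponding point.

A nontrivial rotation through an angle $\alpha$ has trace $1+2\cos\alpha$. It fixes exactly two points, and rotates their tangent planes through $\alpha$ and $-\alpha$. Therefore
$$\sum_j\operatorname{Ind}_{\Gamma_j}^G1=\mathrm{reg}_G+2,\qquad\sum_j\operatorname{Ind}_{\Gamma_j}^G\chi_j=\mathrm{reg}_G+2\beta-1 .$$
Let $d_j$ be the different exponent of $E_j=L^{\Gamma_j}$ over $F$, and put $f_j=a(\chi_j)$. Taking conductors gives
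$$\sum_jd_j=d,\qquad\sum_jf_j=2b.$$
As a lattice in $L$, we have $\Lambda_{\Gamma_j}=\mathfrak p_{E_j}^{f_j+d_j}$. By (4.1), the right side of (4.2) is
$$\tfrac32d-3d+\sum_j\big(f_j+\tfrac32d_j\big)-\nu(M^3)=2b-\nu(M^3).$$
Finally $M^3\supseteq T_3\Lambda_{\Gamma_3}$, so (2.1) gives
$$\nu(M^3)\le\left\lfloor\frac{f_3+2d_3}{[G:\Gamma_3]}\right\rfloor .$$

In type (D), the index is $2$ and $2b=a(\operatorname{Ind}\xi)+a(\eta)=f_3+2d_3$. So $\nu(M^3)\le b$.

In type (A), the index is $4$ and $f_3=1$. Also $d_3=2b$, because $\operatorname{Ind}_{\Gamma_3}^G1=1+2\beta$. Since $2b$ is an integer, $\nu(M^3)\le\lfloor b+\frac14\rfloor\le b$.

This proves Proposition 4.1. ∎

## 5. The dimension in characteristic $p$

**Proposition 5.1.** *For an action of any of the four types, $\dim R/pR\le b-e$.*

### 5.1 A global curve and its moduli

By the Katz–Gabber theorem [Ka, Theorem 1.4.1], there is a $G$-cover of $\mathbb P^1_k$ that is étale over $\mathbb G_m$, tame over $\infty$, and totally ramified over $0$ with the given local action.

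Let $\ell>4$ be a multiple of $|G|$. Pull this cover back along a squarefree polynomial of degree $\ell$, and normalize. By Abhyankar's lemma, the resulting cover $\pi\colon Y\to\mathbb P^1$ is unramified over $\infty$. It has exactly $\ell$ branch points, each totally ramified with the given local action. In particular $Y$ is connected. Its genus $g$ satisfies $2g-2=\ell d-2|G|>0$.

The line bundle $(\pi_*T_Y)^G$ has degree $2-\ell e$. By (BM2),
$$R_Y\cong R^{\widehat\otimes\ell}[[u_1,\dots,u_{\ell e-3}]],\qquad\dim R_Y/pR_Y=\ell\,(\dim R/pR+e)-3.\tag{5.1}$$

Let $\mathcal H$ be the $\overline{\mathbb F}_p$-scheme of tricanonically embedded smooth curves of genus $g$ with a faithful $G$-action. It is of finite type [DM, §1]. Put $\gamma=\dim\mathrm{PGL}_{5g-5}$.

A choice of embedding makes $Y$ a $k$-point of $\mathcal H$. The complete local ring of $\mathcal H_k$ at this point is a power series ring in $\gamma$ variables over $R_Y/pR_Y$. Let $\mathcal U$ be the connected component of $\mathcal H$ containing the point. It is defined over a finite field $\mathbb F_{q_0}$.

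**Lemma 5.2.** *Let $Z$ be the $G$-curve at any geometric point of $\mathcal U$.*

1. *The curve $Z/G$ has genus $0$.*
2. *For each character $\chi$ of $G$, the sum of its Artin conductors at the branch points of $Z\to Z/G$ is $\ell\,a(\chi)$.*
3. *In type (M), a point of $Z$ fixed by a nontrivial element of $C$ is fixed by all of $C$, and $C$ acts on its cotangent space by $\psi^{-1}$.*

*Proof.* All three statements hold for $Y$. The character of $G$ on $H^1(Z,\mathbb Q_{p'})$, for a prime $p'\ne p$, is constant on $\mathcal U$. It determines the genus of $Z/G$. By Weil's formula [Se, VI, §4], it also determines the total conductors. This gives (1) and (2).

For each nontrivial subgroup of $C$, the fixed scheme in the universal curve is finite étale over $\mathcal U$, because $p\nmid|C|$. Its degree is $\ell$, as one sees on $Y$. So all these fixed schemes coincide with that of $C$. The character of $C$ on the conormal bundle is locally constant, which gives (3). ∎

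### 5.2 A local count

Let $K=\mathbb F_Q((x))$, and let $\rho\colon\operatorname{Gal}_K\to G$ be a continuous homomorphism. Put $b(\rho)=a(\beta\circ\rho)$. This lies in $\frac1{2m}\mathbb Z_{\ge0}$, and it is zero exactly when $\rho$ is unramified.

Let $\bar\rho$ be the reduction of $\rho$ modulo $P$. Let $E/K$ be the cyclic extension it cuts out, with group $\Delta\subseteq G/P$. In type (M), call $\rho$ *allowed* if either

* $E/K$ is unramified, or
* $E/K$ is totally ramified of degree $m$, and $\Delta$ acts on $\mathfrak p_E/\mathfrak p_E^2$ by $\psi^{-1}$.

In the other types, every $\rho$ is allowed.

The local homomorphisms attached to a point of $\mathcal U(\mathbb F_q)$ are allowed. Indeed, in type (M) an inertia group not contained in $P$ contains a conjugate of a nontrivial element of $C$, so Lemma 5.2(3) applies. Passing to the quotient by $P$ raises the cotangent character to a $p$-power, which leaves $\psi^{-1}$ unchanged.

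**Lemma 5.3.** *For $r>0$, the number of allowed $\rho$ with $b(\rho)=r$ is $O(Q^{r-1})$. The implied constant depends only on $G$ and $r$.*

*Proof.* By local class field theory, $\rho|_{\operatorname{Gal}_E}$ corresponds to a $\Delta$-equivariant homomorphism $\chi\colon E^\times\to P$. Write $U^i=1+\mathfrak p_E^i$. Both $\Delta$ and $E^\times/U^1$ are generated by at most two elements. So $\bar\rho$ and $\chi|_{U^1}$ determine $\rho$ up to $O(1)$ choices.

Let $f$ be the conductor of $\xi\chi$. We read $U^1/U^f$ as the trivial group when $f=0$. All conductors that occur are bounded in terms of $r$, so we may fix them. There are $O(1)$ choices for $\bar\rho$, except in type (D) with $E/K$ ramified.

If $E/K$ is totally ramified of degree $m$, then $a((\operatorname{Ind}\xi)\circ\rho)$ is $f$ plus the different exponent of $E/K$. If $E/K$ is unramified, it is the sum of the conductors of $\xi'\chi$ over the $m$ conjugates $\xi'$ of $\xi$. These formulas give the values of $r$ used below.

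**Type (C).** Here $E=K$, $r=f$, and $|U^1/U^f|=Q^{f-1}$.

**Type (M).** The character $\chi|_{U^1}$ factors through the $\psi$-eigenspace of the $p$-group $U^1/U^f$. Here $\psi$ is lifted to $\mathbb Z_p^\times$ by Teichmüller representatives.

If $E/K$ is unramified, each $U^i/U^{i+1}$ is isomorphic to $\mathbb F_Q[\Delta]$. The eigenspace has order $Q^{f-1}$, and $r=f$.

Otherwise $\Delta$ acts on $U^i/U^{i+1}\cong\mathbb F_Q$ by $\psi^{-i}$, so only the indices $i\equiv-1\pmod m$ contribute. The eigenspace has order at most $Q^{f/m}$, and $r=1+f/m$.

**Type (D).** If $E=K$, argue as in type (C). Suppose $[E:K]=2$. The inclusion $K^\times\subset E^\times$ corresponds to the transfer, which sends an element of $\operatorname{Gal}_K\smallsetminus\operatorname{Gal}_E$ to its square. Such elements generate $\operatorname{Gal}_K$, and every element of $G\smallsetminus P$ has order $2$. Hence $\chi$ is trivial on $K^\times$, and $\chi|_{U^1}$ factors through
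$$U^1/(1+\mathfrak p_K)U^f.$$

If $E/K$ is unramified, this group has order at most $Q^{f-1}$, and $r=f$.

If $E/K$ is ramified with conductor $s$, there are $O(Q^{s-1})$ choices for $E$, by type (C). The graded pieces $U^i/U^{i+1}$ with $i$ even come from $K$, so the group has order at most $Q^{f/2}$. Since $r=s+f/2$, the bound follows.

**Type (A).** Squaring maps $U^i/U^{i+1}$ onto $U^{2i}/U^{2i+1}$. So $U^1/(U^1)^2U^f$ has a filtration with at most $f/2$ nonzero graded pieces, each a quotient of some $U^i/U^{i+1}$. There are three cases.

Suppose $E=K$. The three nontrivial characters of $P$, composed with $\chi$, have conductors $f_1\le f_2\le f_3$. We have $r=(f_1+f_2+f_3)/2$, and $f_3\ge2$ because the ramification is wild. The first two characters determine $\chi$. The count is $O(Q^{(f_1+f_2)/2})$, and $(f_1+f_2)/2\le r-1$.

Suppose $E/K$ is ramified of degree $3$. By equivariance, $\xi\chi$ determines $\chi$. The count is $O(Q^{f/2})$, and $r=1+f/2$.

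Suppose $E/K$ is unramified of degree $3$. All three conductors equal $f\ge2$, and $r=3f/2$. Each graded piece is a quotient of $\mathbb F_Q[\Delta]$, and $|\operatorname{Hom}_\Delta(\mathbb F_Q[\Delta],P)|=Q^2$. The count is $O(Q^f)$, and $f\le r-1$. ∎

### 5.3 Proof of Proposition 5.1

Fix $\ell$, and let $q$ run through the powers of $q_0$. A point of $\mathcal U(\mathbb F_q)$ gives a $G$-curve whose quotient has genus $0$, and so is isomorphic to $\mathbb P^1_{\mathbb F_q}$. The curve therefore arises from a surjection $\rho\colon\operatorname{Gal}_{\mathbb F_q(x)}\to G$.

Fix a decomposition group at each closed point $\mathfrak p$ of $\mathbb P^1$. By Lemma 5.2, the restrictions $\rho_\mathfrak p$ satisfy
$$\sum_\mathfrak p\deg(\mathfrak p)\,b(\rho_\mathfrak p)=\ell b .$$
At the ramified points, there are only finitely many possibilities for the list of pairs $(k_i,r_i)=(\deg\mathfrak p_i,\,b(\rho_{\mathfrak p_i}))$, independently of $q$. For each list there are at most $\prod q^{k_i}$ choices of points. By Lemma 5.3 there are $O(\prod q^{k_i(r_i-1)})$ choices of local homomorphisms. In total there are $O(q^{\ell b})$ choices of local data.

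These data determine $\rho$ up to $O(1)$ choices. To see this, suppose that $\rho$ and $\rho'$ have the same data. Their reductions modulo $P$ differ by an everywhere unramified homomorphism to $G/P$, and there are $m$ of those.

Suppose the reductions agree. They then cut out a curve $X'$ of genus at most $g$. The conjugation action on $P$ factors through $G/P$, so $\rho$ and $\rho'$ agree on every inertia group of the function field of $X'$. Their ratio is thus a homomorphism $\pi_1(X')\to P$, and there are at most $|P|^{2g+1}$ of those. Finally, the restriction of $\rho'$ to the function field of $X'$ determines $\rho'$ up to $|P|$ choices, since $G/P$ is cyclic.

Each $G$-curve has $O(q^\gamma)$ tricanonical embeddings. Hence $\#\mathcal U(\mathbb F_q)=O(q^{\ell b+\gamma})$, and the Lang–Weil estimate gives $\dim\mathcal U\le\ell b+\gamma$. By (5.1),
$$\ell\,(\dim R/pR+e)-3\le\ell b.$$
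Divide by $\ell$ and let $\ell\to\infty$. ∎

## 6. Proofs of Theorems A, B and C

The following is a precise form of Theorem C.

**Theorem 6.1.** *For an action of any of the four types,*
$$R\cong W[[x_1,\dots,x_h]]/(F_1,\dots,F_o),$$
*where $F_1,\dots,F_o,p$ is a regular sequence and $h-o=b-e$.*

*Proof.* Write $R=S/I$ as in Lemma 2.1, with $S=W[[x_1,\dots,x_h]]$. Let $o_1$ be the minimal number of generators of $I$. Lemma 2.1 gives $o_1\le o$. By Krull's height theorem and Propositions 4.1 and 5.1,
$$\dim R/pR\ \ge\ h-o_1\ \ge\ h-o\ \ge\ b-e\ \ge\ \dim R/pR .$$
So equality holds throughout. The $o$ generators of $I$, together with $p$, generate an ideal of height $o+1$ in the regular local ring $S$. They therefore form a regular sequence. ∎

In particular $R$ is flat over $W$. Lemma 2.2 gives a local map from $R$ to a finite extension $\mathcal O$ of $W$, hence compatible deformations over the Artinian quotients of $\mathcal O$. Automorphisms of the disc lift along surjections of test rings, so we may choose compatible representatives. Their limit is an action on $\mathcal O[[z]]$. **Thus every action of the four types lifts.**

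*Proof of Theorem A.* A liftable action has vanishing KGB obstruction [CGH2]. Conversely, a nontrivial action as in the theorem with vanishing KGB obstruction has type (C) or (M), by §2.2. So it lifts. ∎

*Proof of Theorem B.* Every local action of a nontrivial group on the list has one of the four types, so it lifts. There are no other local Oort groups, by [CGH2, Theorem 1.2] and [BrW]. A finite group is an Oort group if and only if all its cyclic-by-$p$ subgroups are local Oort groups [CGH1, Theorem 2.4]. ∎

## 7. Proof of Theorem D

By induction along a chain of subgroups, we may assume that $|H|=p$. If $G=H$, the statement follows from Theorem A. So let $G=\langle\sigma\rangle$ have order $pN$, where $N>1$ is a power of $p$. Put $\tau=\sigma^N$ and $G'=G/H$.

We take $w=\prod_{i=0}^{p-1}\tau^i(z)$. The objects attached to the action of $G'$ on $k[[w]]$ are denoted $\Theta',b',e',h',o'$. The two obstruction spaces are
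$$\mathrm{Ob}=\Lambda/\operatorname{Tr}_G\Theta,\qquad\mathrm{Ob}'=\Lambda'/\operatorname{Tr}_{G'}\Theta',$$
where $\Lambda=t^bk[[t]]\partial_t$ and $\Lambda'=t^{b'}k[[t]]\partial_t$.

For any deformation over $A$, the ring $A[[z]]^H$ is the power series ring over $A$ in the $H$-norm of $z$. This follows from the case $A=k$ by induction on the length of $A$. Consequently the quotient by $H$ commutes with base change, both for discs and for smooth curves. It therefore defines morphisms of deformation functors.

### 7.1 Comparing obstructions

**Lemma 7.1.** *There is a surjective linear map $\kappa\colon\mathrm{Ob}\to\mathrm{Ob}'$ that takes the obstruction of every deformation to the obstruction of its quotient by $H$.*

*Proof.* By functoriality it suffices to treat small extensions $A'\to A$ with one-dimensional kernel $k\varepsilon$. Given a deformation over $A$, lift the action of $\sigma$ to $\tilde\sigma\in\operatorname{Aut}A'[[z]]$. Put
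$$\tilde\tau=\tilde\sigma^N,\qquad \tilde w=\prod_{i=0}^{p-1}\tilde\tau^i(z).$$
Let $\tilde\sigma'\in\operatorname{Aut}A'[[\tilde w]]$ lift the action of $\sigma$ on $A[[z]]^H$. Write
$$\tilde\sigma^{pN}=1+\varepsilon\delta,\qquad(\tilde\sigma')^N=1+\varepsilon\delta'.$$
Then $\delta\in\Lambda$ and $\delta'\in\Lambda'$ represent the two obstructions.

*Step 1: a linear relation.* The maps $\tilde\sigma$ and $\tilde\sigma'$ from $A'[[\tilde w]]$ to $A'[[z]]$ agree modulo $\varepsilon$. So $\tilde\sigma=(1+\varepsilon\zeta)\tilde\sigma'$ on $A'[[\tilde w]]$, for some $\zeta$ in $\Xi:=k[[z]]\partial_w$. Put $\Sigma=1+\sigma+\dots+\sigma^{N-1}$. Iterating gives
$$\tilde\tau(\tilde w)=\tilde w+\varepsilon\,(\delta'+\Sigma\zeta)(w).$$
On the other hand, the definition of $\tilde w$ gives $\tilde\tau(\tilde w)=\tilde w+\varepsilon\,\delta(z)\,w/z$. Hence
$$\delta'+\Sigma\zeta=\mu\,\delta,\qquad\text{where }\ \mu=\frac{w}{z\,(dw/dz)}\in L .$$
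So every pair $(\delta,\delta')$ that arises in this way lies in the fixed $k[[t]]$-module
$$\mathcal R=\{(\delta,\delta')\in\Lambda\oplus\Lambda':\ \mu\delta-\delta'\in\Sigma\,\Xi\}.$$

*Step 2: the relation is single-valued.* Suppose $(0,\delta')\in\mathcal R$, and write $\delta'=\Sigma\zeta$ with $\zeta\in\Xi$. Applying $\sigma-1$ gives $(\tau-1)\zeta=0$. So $\zeta\in\Xi^H=\Theta'$, and $\delta'\in\operatorname{Tr}_{G'}\Theta'$.

*Step 3: the relation contains a pair of generators.* Take $A'=W/p^2$, $A=k$ and $\varepsilon=p$. Choose the lifts with $\tilde\sigma(z)\equiv z\pmod{z^2}$ and $\tilde\sigma'(\tilde w)\equiv\tilde w\pmod{\tilde w^2}$.

Then $\varphi=\tilde\tau(z)-z$ is divisible by $z^2$. So $\tilde\tau(\varphi)=\varphi(z+\varphi)$ is $\varphi$ times a series with constant term $1$. By induction the same holds for each $\tilde\tau^i(\varphi)$. Therefore
$$p\,\delta(z)=\sum_{i=0}^{p-1}\tilde\tau^i(\varphi)=\varphi\Psi,\qquad\Psi(0)=p .$$
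As in Lemma 3.1, $\Psi$ is divisible by $p$. So $\delta(z)$ is $\bar\varphi$ times a unit. The element $\tau$ lies in the last nontrivial ramification group of $G$, so (3.1) shows that $\delta$ generates $\Lambda$. The same argument, applied to $\tilde\sigma'$, shows that $\delta'$ generates $\Lambda'$.

By Steps 2 and 3, $\mathcal R$ defines a surjective $k[[t]]$-linear map $\Lambda\to\mathrm{Ob}'$. By Step 1 it sends $\delta$ to $[\delta']$ for every deformation.

Finally, take $A'=k[\varepsilon]$, $A=k$ and $\tilde\sigma=(1+\varepsilon v)\sigma$. Then $\delta=\operatorname{Tr}_Gv$, while $[\delta']=0$ because the quotient action lifts to $k[\varepsilon]$. So the map factors through $\mathrm{Ob}$. ∎

### 7.2 A relative presentation

Take $Y$ as in §5.1, and put $Y'=Y/H$. Its genus is also at least $2$. Taking the quotient by $H$ gives a map $R_{Y'}\to R_Y$.

**Lemma 7.2.** *The ring $R_Y$ has a presentation as a quotient of a power series ring over $R_{Y'}$ in which the number of variables minus the number of relations is $\ell(b-b')$.*

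*Proof.* By (5.1) and Theorem 6.1, the minimal presentation $R_Y=S/I$ has $n_Y=\ell(h+e)-3$ variables and exactly $\ell o$ relations. Note that $n_Y-\ell o=\ell b-3$.

By (BM2), the local obstructions give an obstruction theory for $Y$ with values in $\mathrm{Ob}^\ell$. The injection $\omega\colon(I/\mathfrak mI)^*\to\mathrm{Ob}^\ell$ of Lemma 2.1 is bijective, by dimension. The same statements hold for $R_{Y'}=S'/I'$ and its map $\omega'$.

Lift $R_{Y'}\to R_Y$ to a map $\alpha\colon S'\to S$. It induces $\bar\alpha\colon I'/\mathfrak m'I'\to I/\mathfrak mI$. Functoriality of obstructions and Lemma 7.1 give
$$\omega'\circ\bar\alpha^*=\kappa^{\oplus\ell}\circ\omega.$$
So $\bar\alpha^*$ is surjective and $\bar\alpha$ is injective. Thus $I$ is generated by $\alpha(I')$ and $\ell(o-o')$ further elements.

Hence $R_Y$ is the quotient of $R_{Y'}\widehat\otimes_WS$ by those elements and by the $n_{Y'}$ elements $x'\otimes1-1\otimes\alpha(x')$, where $x'$ runs through the variables of $S'$. The number of variables minus the number of relations is
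$$(n_Y-\ell o)-(n_{Y'}-\ell o')=\ell(b-b').\qquad ∎$$

### 7.3 The closed fibre

**Lemma 7.3.** *The closed fibre of $R_{Y'}\to R_Y$ has dimension at most $\ell(b-b')$.*

*Proof.* Let $\widetilde{\mathcal U}\to\mathcal U$ parametrize, in addition, a tricanonical embedding of the quotient by $H$. It maps to the scheme $\mathcal H'$ of tricanonically embedded $G'$-curves. At our point, the complete local ring of the fibre of this map is a power series ring in $\gamma$ variables over the closed fibre in question.

By semicontinuity of fibre dimension, it suffices to show that the fibres over $\overline{\mathbb F}_p$-points of $\mathcal H'$ have dimension at most $\gamma+\ell(b-b')$.

Fix such a point with nonempty fibre. Let $\mathbb F_q$ be a field over which the point and $\mathcal U$ are defined. The point gives a homomorphism $\rho'\colon\operatorname{Gal}_{\mathbb F_q(x)}\to G'$. Each $\mathbb F_q$-point of the fibre comes from a lift $\rho\colon\operatorname{Gal}_{\mathbb F_q(x)}\to G$ of $\rho'$. Each lift accounts for $O(q^\gamma)$ points, because the quotient curve has finitely many automorphisms.

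Let $f_\mathfrak p$ and $f'_\mathfrak p$ be the conductors of $\rho$ and $\rho'$ at a closed point $\mathfrak p$. By Lemma 5.2,
$$\sum_\mathfrak p\deg(\mathfrak p)\,(f_\mathfrak p-f'_\mathfrak p)=\ell(b-b').$$
Suppose $f_\mathfrak p>0$, and put $Q=q^{\deg\mathfrak p}$ and $u=f_\mathfrak p-1$. Two local lifts of conductor $f_\mathfrak p$ differ by a character killed by $p$ and trivial on $U^{u+1}$. Such a character is determined, up to $O(1)$ choices, by the graded pieces $U^i/U^{i+1}$ with $p\nmid i$. So there are $O(Q^{u-\lfloor u/p\rfloor})$ local lifts.

If $\rho'$ is ramified at $\mathfrak p$, put $u'=f'_\mathfrak p-1$. Then $\rho'$ is nontrivial on $U^{u'}$, so $\rho$ is nontrivial on $(U^{u'})^p\subseteq U^{pu'}$. Hence $\lfloor u/p\rfloor\ge u'$, and there are $O(Q^{f_\mathfrak p-f'_\mathfrak p})$ local lifts.

If $\rho'$ is unramified at $\mathfrak p$, there are $O(Q^{f_\mathfrak p-1})$ local lifts. There are also at most $Q$ choices for a point $\mathfrak p$ of the given degree.

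The local data determine $\rho$ up to $|G|$ choices. Multiplying the bounds, there are $O(q^{\ell(b-b')})$ lifts $\rho$. The Lang–Weil estimate finishes the proof. ∎

### 7.4 Conclusion

By Lemma 7.3, the relations of Lemma 7.2 become a regular sequence modulo the maximal ideal of $R_{Y'}$. Therefore $R_Y$ is flat over $R_{Y'}$ [Ma, Corollary to Theorem 22.5]. For the same reason, $R_Y\widehat\otimes_{R_{Y'}}\mathcal O$ is flat over $\mathcal O$ for every local $W$-algebra map $R_{Y'}\to\mathcal O$.

Now take the given lift of the $G'$-action to $\mathcal O[[w]]$. There is a formal deformation $\mathcal Y'$ of $Y'$ over $\mathcal O$ whose completion at each ramification point is isomorphic to this lift. To construct it, proceed one small extension at a time. The global deformation lifts by (BM2). The global tangent space surjects onto the sum of the local ones, so the lift can be adjusted until the chosen local isomorphisms extend.

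The deformation $\mathcal Y'$ defines a map $R_{Y'}\to\mathcal O$. Apply Lemma 2.2 to $R_Y\widehat\otimes_{R_{Y'}}\mathcal O$. We obtain a finite extension $\mathcal O'$ and a formal deformation $\mathcal Y$ of $Y$ over $\mathcal O'$ with
$$\mathcal Y/H\cong\mathcal Y'\widehat\otimes_{\mathcal O}\mathcal O'.$$
The isomorphisms at finite levels are compatible, because $Y'$ has no infinitesimal automorphisms. Completing $\mathcal Y$ at a ramification point gives the lift required in Theorem D. ∎
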